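\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\proc}[1]{\medbreak\noindent{\it #1}\hspace{1ex}\ignorespaces}
\newcommand{\ep}{\noindent{\hfill $\Box$}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

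\begin{document}

\title[Homogeneous vector fields in every dimension]{A flower theorem for almost every homogeneous vector field in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We shall prove that, for almost every homogeneous vector field on $\C^n$, the largest open set of
forward complete real trajectories is the finite union of the basins of the attracting characteristic
directions. We shall deduce an asymptotic description, in a full neighbourhood of the origin, of every
germ tangent to the identity with such a leading term. We shall also prove a Poincar\'e-Bendixson theorem
valid in every dimension: for almost every direction of complex time, a bounded trajectory of an entire
vector field tends to the singular set.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to describe the real flow of a generic homogeneous vector field on $\C^n$,
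for arbitrary $n$, and to apply this description to germs tangent to the identity.

A germ of $(\C^n,O)$ tangent to the identity, other than the identity itself, has the form
\[
f(z)=z+Q(z)+O(|z|^{\nu+2})\;,
\]
where the \emph{leading term} $Q\ne0$ is a homogeneous vector field of degree $\nu+1\ge2$. When $n=1$,
the Leau-Fatou flower theorem (see \cite{milnor}) says that a nonzero orbit staying near the origin
converges to it along one of $\nu$ attracting directions, and Camacho \cite{camacho} showed that $f$ is
topologically conjugated to the time-1 map of~$Q$. When $n\ge2$, the work of \'Ecalle \cite{ecalle} and
Hakim \cite{hakim97,hakim98} (see also \cite{arra}) produces an open set of orbits converging to the origin
along each \emph{attracting characteristic direction} of~$Q$. Their construction takes place near a single
line, and gives no information about the other orbits. Whether the set of non-escaping points has
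interior, and how the orbits behave there, are among the first questions in Abate's list \cite{abaopen}.

Abate and Tovena \cite{ab} proposed to start from the real trajectories of~$Q$. They showed that these
project to the geodesics of a meromorphic connection along a foliation of $\PP^{n-1}(\C)$. For $n=2$ the
foliation has a single leaf, and they proved a Poincar\'e-Bendixson theorem for the geodesics that do not
cross themselves infinitely often. Abate and Bianchi \cite{abbi} extended this to compact Riemann
surfaces, with the stated aim of reaching homogeneous vector fields in dimension $n\ge3$; Novikov, Shapiro
and Tahar \cite{nst} later showed that transversally Cantor limit sets have to be added to their list.

To our knowledge, the subsequent descriptions of the global dynamics concern either dimension two (see,
e.g., \cite{bct,kach}) or special classes of germs, such as the reduced germs with a hypersurface of fixed
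points in the flower theorems of L\'opez-Hernanz and Rosas \cite{lhr} and Morvan \cite{morvan}. It has
also become clear that Hakim's basins are not the only open sets of convergent orbits. Kachkachi
\cite{kach} describes a quadratic field on $\C^2$ with infinitely many domains attached to closed
geodesics, and Buff and Raissy \cite{bura} announced maps with infinitely many spiralling domains.

For $n\ge3$ the leaves are in general transcendental, so the results on compact Riemann surfaces do not
apply. Nor can one expect to classify the limit sets of all geodesics of all fields, because every
polynomial flow on $\C^{n-1}$ occurs among them (Example~7.1). We shall show that there is nevertheless a
simple answer for almost every field.

To state it, let us fix some notation. Let $\Hh$ be the space of homogeneous vector fields of degree
$\nu+1$ on $\C^n$, let $\Pp$ be the space of homogeneous polynomials of degree~$\nu$, and let $R(z)=z$ be
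the radial field. For $Q\in\Hh$, let $\gamma_z\colon[0,T_z)\to\C^n$ be the maximal real trajectory issuing
from~$z$. We say that $z$ is \emph{complete} if $T_z=\infty$, and that it \emph{blows up} otherwise. The
\emph{Fatou set} $F(Q)$ is the interior of the set of complete points. Its complement $J(Q)$ is the
closure of the set of points that blow up.

Each attracting characteristic direction (see Section~\ref{sec_prel} for the definitions) contains exactly
$\nu$ nonzero vectors $p$ with $Q(p)=-p/\nu$. We call them \emph{attracting vectors}. The \emph{basin}
of $p$ is the open set $\Aa(p)$ of complete points $z$ such that $t^{1/\nu}\gamma_z(t)\to p$.

\begin{theo}\label{main}
For all $n\ge2$ and $\nu\ge1$ there is a $G_\delta$ set $\Gg\subset\Hh$, whose complement has Lebesgue
measure zero, such that every $Q\in\Gg$ has the following properties:
\begin{enumerate}
\item[(i)] The connected components of $F(Q)$ are the basins of the attracting vectors. In particular there
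are at most $(\nu+1)^n-1$ of them, and the points that blow up are dense in the complement of the basins.
\item[(ii)] For almost every $z\in\C^n$, either
\begin{itemize}
\item[(a)] $z$ belongs to a basin; or
\item[(b)] $\gamma_z$ tends to the origin, with $\limsup_{t\to\infty}t|\gamma_z(t)|^\nu=\infty$; or
\item[(c)] $\gamma_z$ is unbounded.
\end{itemize}
\item[(iii)] Case {\rm(c)} holds on a dense $G_\delta$ subset of $J(Q)$.
\end{enumerate}
Furthermore, if all the characteristic directions of a field $Q\in\Hh$ are simple, then $Q+\ell R\in\Gg$
for almost every $\ell\in\Pp$.
\end{theo}

The fields $Q+\ell R$ induce the same foliation and different connections along it (cp.~\cite{dg}). So the
last assertion applies to \emph{every} foliation with simple singularities, however complicated its leaves
are. It says that, for almost every connection, an open set of complete geodesics consists of geodesics
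tending to attracting poles. No assumption on self-intersections is made. The exceptional set of fields
cannot be dispensed with (Example~7.2).

Our second result concerns \emph{all} germs whose leading term is in $\Gg$. The \emph{Hakim basins} of $f$
consist of the points $z$ such that $k^{1/\nu}f^k(z)$ tends to an attracting vector.

\begin{theo}\label{germs}
Let $f$ be a germ tangent to the identity with leading term $Q\in\Gg$. For every $\eps>0$ there exist
$r,\delta>0$ such that the following hold whenever $0<|z|<\delta$:
\begin{enumerate}
\item[(i)] if $\dist(z,J(Q))\ge\eps|z|$, then $z$ belongs to a Hakim basin of~$f$;
\item[(ii)] if $\dist(z,J(Q))<\eps|z|$, then some point within distance $2\eps|z|$ of $z$ has an orbit
leaving the ball of radius $r$ about the origin.
\end{enumerate}
\end{theo}

Notice that $r$ does not depend on~$z$. Let us call \emph{parabolic domain} a non-empty open set on which
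the iterates of $f$ are defined and converge uniformly to~$O$. We get the following converse to Hakim's
theorem.

\begin{cor}\label{converse}
Let $Q\in\Gg$.
\begin{enumerate}
\item[(i)] All germs with leading term $Q$ have a parabolic domain if and only if $Q$ has an attracting
characteristic direction.
\item[(ii)] If $\Omega$ is a parabolic domain of a germ with leading term $Q$, and $\Omega$ does not meet
the Hakim basins, then $\Omega$ is \emph{thin}: $\dist(z,\C^n\setminus\Omega)=o(|z|)$ as $z\to O$
in~$\Omega$.
\end{enumerate}
\end{cor}

For the time-1 map of $Q$ there are no such thin domains, by Theorem~\ref{main}. We do not exclude that
higher order terms create them.

One ingredient of Theorem~\ref{main} has nothing to do with homogeneity. It is a Poincar\'e-Bendixson
theorem for arbitrary holomorphic vector fields.

\begin{theo}\label{pb}
Let $X$ be a holomorphic vector field on an open set $D\subseteq\C^n$, and let $z\in D$. For all
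$\theta\in\R$ outside a meagre set of measure zero, either the real trajectory of $e^{i\theta}X$ issuing
from $z$ is not relatively compact in~$D$, or its $\omega$-limit set consists of zeros of~$X$.
\end{theo}

For polynomial fields with $n=1$ this is part of the theory of Douady, Estrada and Sentenac (see
\cite{bd}). In higher dimension, the closest result we know is due to Forn\ae ss and Sibony
\cite{fs95,fs99}: for a Baire generic holomorphic Hamiltonian, the set of bounded orbits has empty
interior. Corollary~\ref{corpb} gives measure zero, for almost every rotation of any nonzero divergence-free field.
Limit sets of the complex leaves are a different problem, for which we refer to \cite{iva}.

The idea of the proofs is the following. Rotating the time by a small angle $\theta$ only slides a
trajectory along its complex leaf, by about $\theta T$ at time~$T$; so there is no exponential sensitivity
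to this parameter. At a density point of the set of angles giving bounded trajectories, this allows us to
apply the Cauchy estimates on arbitrarily large discs, and Theorem~\ref{pb} follows. To find the direction
of convergence to the origin we must study the rescaled field $Q+R/\nu$, whose time cannot be rotated by
changing~$Q$. We shall see that the deformation $Q+\ell R$ can be solved explicitly, and that it slides the
trajectory by the integral of~$\ell$. A volume estimate then shows that this integral grows linearly when
$\ell$ is the divergence of~$Q$. The use of density points is modelled on the classical theory of angular
limits of Privalov and Plessner, and the passage from real to complex time is in the spirit of
Forstneri\v c \cite{for}.

The paper is organized as follows. Section~\ref{sec_prel} contains definitions and two elementary lemmas.
In Section~\ref{sec_pb} we prove Theorem~\ref{pb}. In Section~\ref{sec_def} we study the deformation
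$Q+\ell R$, and in Section~\ref{sec_fatou} we prove Theorem~\ref{main}. Section~\ref{sec_germs} is devoted
to germs, and Section~\ref{sec_ex} to examples.

\section{Preliminary notions}\label{sec_prel}

We denote by $|\cdot|$ the Euclidean norm, by $B(z,r)$ the open ball of centre $z$ and radius~$r$, and by
$B_r$ the ball $B(O,r)$. All measures are Lebesgue measures. We put $\|\ell\|=\max_{|z|=1}|\ell(z)|$ for
$\ell\in\Pp$. Trajectories are always taken in positive real time.

Let $X$ be a holomorphic vector field on an open set $D\subseteq\C^n$. For $t\in\C$, let $\phi_X(t,z)$ be
the position at time $1$ of the trajectory of $tX$ issuing from~$z$, when it exists. The domain of
$\phi_X$ is open, and star-shaped in~$t$. The map $\phi_X$ is holomorphic in $(t,z)$ and in any parameter
on which $X$ depends holomorphically, and $\de_t\phi_X=X\circ\phi_X$.

\proc{Remark 2.1.}
Given a compact set $K\subset D$, there are $\delta>0$ and a compact set $K'\subset D$ such that
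$\phi_X(t,z)\in K'$ for $z\in K$ and $|t|<\delta$. If the trajectory of $z$ stays in~$K$, these local
solutions patch together along $[0,\infty)$. The $\delta$-neighbourhood of $[0,\infty)$ in $\C$ is convex,
and so $\phi_X(t,z)$ is defined and belongs to $K'$ for all $t$ in this neighbourhood.
\medbreak

A zero $p$ of $X$ is \emph{hyperbolic} if no eigenvalue of $DX(p)$ has zero real part, and it is a
\emph{sink} if all of them have negative real part. By the stable manifold theorem, the points whose
trajectories converge to a hyperbolic zero other than a sink form a null set.

\proc{Definition 2.1.}
A direction $[v]\in\PP^{n-1}(\C)$ is \emph{characteristic} for $Q\in\Hh$ if $Q(v)=cv$ for some $c\in\C$.
Since $DQ(v)v=(\nu+1)cv$, the map $DQ(v)-c\,\id$ then induces an endomorphism $L_v$ of $\C^n/\C v$. The
direction is \emph{simple} if $L_v$ is invertible, and \emph{non-degenerate} if $c\ne0$. In the latter
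case the eigenvalues of $L_v/(\nu c)$ are its \emph{directors}, and $[v]$ is \emph{attracting} if they all
have positive real part.
\medbreak

The characteristic directions are the singular points of the foliation induced by~$Q$, and $L_v$ is the
linear part of the foliation at~$[v]$. In particular simple directions are isolated. Replacing $Q$ by
$Q+\ell R$ changes neither the characteristic directions nor the maps $L_v$, and it replaces $c$ by
$c+\ell(v)$.

Homogeneity gives
\begin{equation}\label{homog}
\phi_Q(t,\lambda z)=\lambda\,\phi_Q(\lambda^\nu t,z)\qquad(\lambda\in\C^*)\;.
\end{equation}
Hence $F(Q)$ and $J(Q)$ are invariant under positive dilations. Put
\[
Y_Q=Q+\frac1\nu R\;.
\]
A direct computation shows that the trajectory of $Y_Q$ issuing from $z$ is
\begin{equation}\label{resc}
w(\tau)=e^{\tau/\nu}\,\gamma_z(e^\tau-1)\;.
\end{equation}
So $w$ is bounded if and only if $z$ is complete and $t|\gamma_z(t)|^\nu$ is bounded.

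The zeros of $Y_Q$ are the origin, where $DY_Q=\id/\nu$, and the nonzero vectors $p$ with $Q(p)=-p/\nu$.
There are $\nu$ of these on each non-degenerate characteristic direction. The eigenvalues of $DY_Q(p)$ are
$-1$ and the negatives of the directors. Therefore the attracting vectors are the sinks of $Y_Q$, and
$\Aa(p)$ is the basin of the sink~$p$; in particular it is open and connected. By B\'ezout's theorem there
are at most $(\nu+1)^n-1$ sinks. We denote by $\Aa(Q)$ the union of their basins. Since sinks persist
under perturbation, the set $\{(Q,z): z\in\Aa(Q)\}$ is open in $\Hh\times\C^n$.

The next lemma is an a priori bound of Keller-Osserman type, proved by a standard rescaling argument.

\begin{lemma}\label{ko}
Let $y$ be a holomorphic map from the disc $\{|t-t_0|<\delta\}$ to $\C^n$, and let $c>0$. Assume that
$|y'(t)|\ge c|y(t)|^{\nu+1}$ whenever $|y(t)|\ge|y(t_0)|$. Then $|y(t_0)|^\nu\le4/(c\delta)$.
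\end{lemma}

\proc{Proof.}
We can assume that $y(t_0)\ne O$ and, decreasing $\delta$ slightly, that $y$ is holomorphic on the closed
disc. Let $t_1$ be a maximum point of $(\delta-|t-t_0|)|y(t)|^\nu$, and put $2s=\delta-|t_1-t_0|>0$. Then
$|y(t_1)|\ge|y(t_0)|$, and $|y(t)|\le2|y(t_1)|$ for $|t-t_1|\le s$. The Cauchy estimates give
$c|y(t_1)|^{\nu+1}\le2|y(t_1)|/s$. Hence $\delta|y(t_0)|^\nu\le2s|y(t_1)|^\nu\le4/c$.
\ep
\medbreak

\begin{lemma}\label{vitali}
Let $X$ be a holomorphic vector field on $\C^n$, and let $U$ be a connected open set whose trajectories
are uniformly bounded. If the trajectories issuing from a subset of $U$ of positive measure converge to a
point~$p$, then all the trajectories issuing from $U$ converge to~$p$.
\end{lemma}

\proc{Proof.}
The maps $\phi_X(t,\cdot)$, $t\ge0$, form a normal family on~$U$. Every limit as $t\to\infty$ is equal to
$p$ on a set of positive measure, and hence on all of~$U$.
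\ep
\medbreak

\proc{Definition 2.2.}
A closed set $E\subseteq\R^m$ is \emph{non-porous} at $x\in E$ if $\dist(y,E)=o(|y-x|)$ as $y\to x$.
\medbreak

A closed set is clearly non-porous at each of its density points. So, by Lebesgue's theorem, it is
non-porous at almost all of its points.

\section{$\omega$-limit sets of bounded trajectories}\label{sec_pb}

\proc{Proof of Theorem~\ref{pb}.}
Let $K\subset D$ be compact, and let $E$ be the set of $\theta$ such that the trajectory of $e^{i\theta}X$
issuing from $z$ stays in~$K$. This set is closed. The points of $E$ where it fails to be non-porous form
a null set contained in $\de E$, which is nowhere dense. Since $D$ is exhausted by countably many compact
sets, it suffices to prove that
\begin{equation}\label{goalpb}
\lim_{T\to\infty}X\bigl(\phi_X(Te^{i\theta_0},z)\bigr)=O
\end{equation}
whenever $E$ is non-porous at~$\theta_0$.

Take $\delta$ and $K'$ as in Remark~2.1, and let $M$ be the maximum of the norm on~$K'$. Fix $\Lambda>0$.
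If $T$ is large enough, then for every $\theta$ with $|\theta-\theta_0|\le\Lambda/T$ there is
$\theta'\in E$ with $|\theta-\theta'|<\delta/(2T)$. The segment $e^{i\theta}[0,2T]$ then lies in the
$\delta$-neighbourhood of the ray $e^{i\theta'}[0,\infty)$. By Remark~2.1, applied to $e^{i\theta'}X$, the
map $\phi_X(\cdot,z)$ is defined on this segment and takes it into~$K'$.

Thus $\phi_X(\cdot,z)$ is holomorphic and bounded by $M$ on the sector
\[
\{se^{i\theta}: 0<s<2T,\ |\theta-\theta_0|<\Lambda/T\}\;.
\]
For $T\ge\Lambda$ this sector contains the disc of centre $Te^{i\theta_0}$ and radius
$T\sin(\Lambda/T)\ge\Lambda/2$. The Cauchy estimates give
$|X(\phi_X(Te^{i\theta_0},z))|\le2M/\Lambda$ for all large~$T$. Since $\Lambda$ is arbitrary,
\eqref{goalpb} follows.
\ep
\medbreak

We record some consequences, which will not be needed in the sequel.

\begin{cor}\label{corpb}
Let $X\not\equiv O$ be a holomorphic vector field on a connected open set $D\subseteq\C^n$. For almost
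every $\theta$, the field $e^{i\theta}X$ has the following properties:
\begin{enumerate}
\item[(i)] If $\dv X\equiv0$, the points with relatively compact trajectory form a null set.
\item[(ii)] If $DX$ is invertible at each zero of~$X$, then almost every point with relatively compact
trajectory is in the basin of a sink.
\item[(iii)] If, in addition to the hypothesis in {\rm(ii)}, $D=\C^n$ and $X$ is a polynomial field of
degree $\nu+1\ge2$ whose top degree part vanishes only at~$O$, then the interior of the set of complete
points is the union of the basins of the sinks.
\end{enumerate}
\end{cor}

\proc{Proof.}
By Theorem~\ref{pb} and Fubini's theorem, for almost every $\theta$ and almost every $z$ with relatively
compact trajectory, the $\omega$-limit set of $z$ consists of zeros. Fix such a $\theta$, and put
$Z=e^{i\theta}X$.

(i) The points whose trajectories stay in a given compact set form a forward invariant set of finite
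volume, and the flow preserves the volume. By the Poincar\'e recurrence theorem almost every such point
belongs to its own $\omega$-limit set. So almost every such point is a zero of~$X$, and the zeros form a
null set.

(ii) The zeros are isolated, and we can assume that they are all hyperbolic for $Z$ by discarding
countably many values of~$\theta$. The $\omega$-limit set of a relatively compact trajectory is connected;
so, if it consists of zeros, it is a single point. The zeros that are not sinks attract a null set.

(iii) There are $c,r_0>0$ such that $|Z(z)|\ge c|z|^{\nu+1}$ for $|z|\ge r_0$. Let $U$ be a ball whose
closure lies in the interior of the set of complete points. There is $\delta>0$ such that
$\phi_Z(\zeta,z)$ is complete for $z\in U$ and $|\zeta|<\delta$. For real $t\ge0$ the time-$t$ map
preserves~$Z$, and so $\zeta\mapsto\phi_Z(t,\phi_Z(\zeta,z))$ solves $y'=Z(y)$ on $\{|\zeta|<\delta\}$.
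Lemma~\ref{ko} gives $|\phi_Z(t,z)|\le\max\{r_0,(4/c\delta)^{1/\nu}\}$. By (ii) and Lemma~\ref{vitali},
$U$ is contained in the basin of a sink. The opposite inclusion is clear.
\ep
\medbreak

\section{Deformations of the connection}\label{sec_def}

In this section we prove an analogue of Theorem~\ref{pb} for the rescaled field $Y_Q$, in which the role
of the angle $\theta$ is played by a polynomial $\ell\in\Pp$. No hypothesis on $Q\in\Hh$ is needed.

Given $Q$ and~$z$, we shall write $Y_\ell=Y_Q+\ell R=Y_{Q+\ell R}$, and we shall denote by $w_\ell$ the
trajectory of $Y_\ell$ issuing from~$z$. We abbreviate $Y_0$ and $w_0$ to $Y$ and~$w$, and for $h\in\Pp$
we put
\[
a_h(T)=\int_0^T h\bigl(w(\tau)\bigr)\,d\tau\;.
\]

The main point is that the dependence of a bounded trajectory on $\ell$ grows only linearly with time,
whatever the Lyapunov exponents of $Y$ are.

\begin{lemma}\label{slide}
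Let $\Bb\subset\Hh$ be bounded, and let $M>0$. There exist $\eta,C>0$ with the following property. Let
$Q\in\Bb$ and $z\in\C^n$ be such that $|w(\tau)|\le M$ for all $\tau\ge0$, and let $T\ge1$ and $h\in\Pp$.
\begin{enumerate}
\item[(i)] If $\|h\|T\le\eta$, then $w_h$ is defined on $[0,T]$, and $|w_h(T)-w(T)|\le C\|h\|T$.
\item[(ii)] We have
\[
\Bigl|\frac{\de}{\de\zeta}\Big|_{\zeta=0}w_{\zeta h}(T)-\nu\,a_h(T)\,Y\bigl(w(T)\bigr)\Bigr|\le C\|h\|\;.
\]
\end{enumerate}
\end{lemma}

\proc{Proof.}
(i) As in Remark~2.1, there is $\delta\in(0,1)$, depending only on $\Bb$ and~$M$, such that $w$ extends to
a holomorphic solution of $w'=Y(w)$ on the $\delta$-neighbourhood $N$ of $[0,\infty)$ in~$\C$, with
$|w|\le M+1$. Put $g=\nu\,h\circ w$. Then $|g|\le\sigma$ on~$N$, where $\sigma=\nu(M+1)^\nu\|h\|$. We
choose $\eta$ so that $\|h\|T\le\eta$ implies
\begin{equation}\label{small}
41\,\sigma T\le\delta/2\;.
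\end{equation}

Let $b$ be the holomorphic solution on $N$ of the linear equation
\[
b'=1-(1-g)\,b\;,\qquad b(0)=1\;.
\]
Integrating along the segment from $0$ to $\tau\in N$, we have
\[
b(\tau)-1=\int_0^\tau g(s)\exp\Bigl(-(\tau-s)+\int_s^\tau g\Bigr)\,ds\;.
\]
On this segment $\Re(\tau-s)\ge|\tau-s|-3$, and $\sigma\le1/2$ by \eqref{small}. Hence
\begin{equation}\label{bnear}
|b(\tau)-1|\le\sigma e^3\int_0^\infty e^{-x/2}\,dx\le41\,\sigma\le\frac12\qquad(\tau\in N)\;.
\end{equation}
So we can define $W=b^{1/\nu}w$ on~$N$, using the principal branch. Since $b'/b=1/b-1+\nu h(w)$, the
homogeneity of $Q$ and $h$ gives
\begin{align*}
W'&=b^{1/\nu}\Bigl(Q(w)+\frac w\nu+\frac{b'}{\nu b}\,w\Bigr)
=b^{1/\nu}\Bigl(Q(w)+h(w)\,w+\frac{w}{\nu b}\Bigr)\\
&=\frac1b\Bigl(Q(W)+h(W)\,W+\frac W\nu\Bigr)=\frac1b\,Y_h(W)\;.
\end{align*}

Now let $\tau(s)$, for real $s\ge0$, be the solution of $d\tau/ds=b(\tau)$ with $\tau(0)=0$. By
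\eqref{small} and \eqref{bnear}, for $s\le T$ we have $|\tau(s)-s|\le41\sigma s\le\delta/2$ as long as
$\tau(s)$ is defined. So $\tau$ stays in a compact subset of~$N$, and it is defined on all of $[0,T]$. The
curve $s\mapsto W(\tau(s))$ is a trajectory of $Y_h$ issuing from~$z$, that is
\begin{equation}\label{exact}
w_h(s)=b\bigl(\tau(s)\bigr)^{1/\nu}\,w\bigl(\tau(s)\bigr)\qquad(0\le s\le T)\;.
\end{equation}
Both $w$ and $w'=Y(w)$ are bounded on $N$ in terms of $\Bb$ and~$M$. The estimate in (i) thus follows from
\eqref{exact}, \eqref{bnear} and $|\tau(T)-T|\le41\sigma T$.

(ii) The derivative $u(\tau)=\de_\zeta|_{\zeta=0}\,w_{\zeta h}(\tau)$ is the solution of
\begin{equation}\label{var}
u'=DY(w)\,u+h(w)\,w\;,\qquad u(0)=O\;.
\end{equation}
Let $\beta$ solve $\beta'=-\beta+\nu h(w)$ with $\beta(0)=0$. Then $|\beta|\le\nu M^\nu\|h\|$ on
$[0,\infty)$, and $(\nu a_h-\beta)'=\beta$. Euler's identity gives $DY(w)w=(\nu+1)Y(w)-w$, and using this
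one checks that
\[
u=(\nu a_h-\beta)\,Y(w)+\frac\beta\nu\,w
\]
satisfies \eqref{var}. The assertion follows.
\ep
\medbreak

\begin{prop}\label{dens}
Let $Q\in\Hh$, $z\in\C^n$ and $M>0$. Let $E\subseteq\Pp$ be the closed set of $\ell$ such that
$|w_\ell(\tau)|\le M$ for all $\tau\ge0$. Assume that $0\in E$ and that $E$ is non-porous at~$0$. Then for
every $h\in\Pp$ we have
\[
\lim_{T\to\infty}\frac{a_h(T)}T\;Y\bigl(w(T)\bigr)=O\;.
\]
\end{prop}

\proc{Proof.}
Take $\eta$ and $C$ from Lemma~\ref{slide}, with $\Bb=\{Q+\ell R:\|\ell\|\le1\}$, and fix $\Lambda>0$. For
$|\zeta|\le\Lambda$ put $\ell=\zeta h/T$, and let $\ell'$ be a point of $E$ nearest to~$\ell$. By
non-porosity, $T\|\ell-\ell'\|\to0$ as $T\to\infty$, uniformly in~$\zeta$. For large $T$ we can therefore
apply Lemma~\ref{slide}.(i) to the field $Q+\ell'R$ and the polynomial $\ell-\ell'$. We find that $w_\ell$
is defined on $[0,T]$, and that $|w_\ell(T)|\le M+1$.

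So, for large~$T$, the map $\zeta\mapsto w_{\zeta h/T}(T)$ is holomorphic and bounded by $M+1$ on the disc
$\{|\zeta|<\Lambda\}$. The Cauchy estimates at $\zeta=0$ and Lemma~\ref{slide}.(ii) give
\[
\frac{\nu\,|a_h(T)|}T\,\bigl|Y\bigl(w(T)\bigr)\bigr|\le\frac{M+1}\Lambda+\frac{C\|h\|}T\;.
\]
Letting first $T$ and then $\Lambda$ tend to infinity, we are done.
\ep
\medbreak

To use this proposition we need a polynomial $h$ for which $a_h$ grows linearly. The divergence of $Q$
belongs to~$\Pp$, and the next lemma shows that it has this property along almost every bounded
trajectory. Let $K_M(Q)$ be the compact set of points whose $Y_Q$-trajectory stays in $\overline{B_M}$.

\begin{lemma}\label{volume}
Let $Q\in\Hh$ and $M>0$. For almost every $z\in K_M(Q)$ we have
\begin{equation}\label{drift}
\limsup_{T\to\infty}\frac1T\,\Re a_{\dv Q}(T)\le-\frac n\nu\;.
\end{equation}
\end{lemma}

\proc{Proof.}
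For each integer $k\ge1$, the time-$k$ map $\psi_k$ of $Y_Q$ is holomorphic and injective near $K_M(Q)$,
and it sends $K_M(Q)$ into $\overline{B_M}$. Hence
\[
\int_{K_M(Q)}|\det D\psi_k|^2\le\vol(B_M)\;.
\]
It follows that $\sum_kk^{-2}|\det D\psi_k(z)|^2$ converges for almost every $z\in K_M(Q)$. For such a $z$
we have $|\det D\psi_k(z)|\le k$ for all large~$k$. Since $\dv Y_Q=\dv Q+n/\nu$, Liouville's formula gives
\[
\Re a_{\dv Q}(k)+\frac n\nu\,k=\log|\det D\psi_k(z)|\le\log k\;.
\]
The derivative of $a_{\dv Q}$ is bounded, and \eqref{drift} follows.
\ep
\medbreak

\begin{theo}\label{pbresc}
Let $Q\in\Hh$. For almost every $\ell\in\Pp$ and almost every $z\in\C^n$, either the trajectory $w_\ell$
is unbounded, or its $\omega$-limit set consists of zeros of $Y_\ell$.
\end{theo}

\proc{Proof.}
Fix an integer $M\ge1$, and consider the closed set
\[
\Kk=\{(\ell,z)\in\Pp\times\C^n: z\in K_M(Q+\ell R)\}\;.
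\]
By Fubini's theorem, almost every $(\ell,z)\in\Kk$ satisfies both of the following Borel conditions:
\begin{itemize}
\item[(a)] $\ell$ is a density point of $\{\ell'\in\Pp:(\ell',z)\in\Kk\}$;
\item[(b)] \eqref{drift} holds for the field $Q+\ell R$ and the point~$z$.
\end{itemize}
Indeed, (a) holds almost everywhere on each slice with $z$ fixed, by Lebesgue's theorem, and (b) holds
almost everywhere on each slice with $\ell$ fixed, by Lemma~\ref{volume}.

Take such a pair. By (a), Proposition~\ref{dens} applies to the field $Q+\ell R$; we use it with
$h=\dv(Q+\ell R)$. By (b), $|a_h(T)|\ge nT/(2\nu)$ for all large~$T$. Hence $Y_\ell(w_\ell(T))\to O$.
Taking the union over $M$ and using Fubini's theorem once more, we get the assertion.
\ep
\medbreak

\section{The Fatou set of a homogeneous vector field}\label{sec_fatou}

We can now define the set appearing in Theorem~\ref{main}.

\proc{Definition 5.1.}
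We denote by $\Gg$ the set of $Q\in\Hh$ such that $O$ is the only zero of~$Q$, and such that
$K_M(Q)\setminus\Aa(Q)$ is a null set for every $M>0$.
\medbreak

\begin{prop}\label{generic}
If all the characteristic directions of $Q\in\Hh$ are simple, then $Q+\ell R\in\Gg$ for almost every
$\ell\in\Pp$. The set $\Gg$ is a $G_\delta$, and its complement in $\Hh$ is a null set.
\end{prop}

\proc{Proof.}
Assume that all the characteristic directions of $Q$ are simple. They are isolated, and so there are
finitely many of them. If $Q(v)=cv$ with $v\ne O$, and $\alpha$ is an eigenvalue of~$L_v$, then
$\alpha\ne0$, and the equation
\[
\Re\frac{c+\ell(v)}\alpha=0
\]
defines a real hyperplane in~$\Pp$. Let $\ell$ be outside these finitely many hyperplanes. Then all the
characteristic directions of $Q+\ell R$ are non-degenerate, and so $O$ is the only zero of $Q+\ell R$.
Moreover no director has zero real part. Thus $Y_\ell$ has finitely many zeros, and all of them are
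hyperbolic.

A bounded trajectory of $Y_\ell$ whose $\omega$-limit set consists of zeros must then converge to one of
them, because this set is connected. The zeros that are not sinks attract a null set. So
Theorem~\ref{pbresc} gives $Q+\ell R\in\Gg$ for almost every~$\ell$.

Next, the set of $(Q,z)$ with $z\in K_M(Q)\setminus\Aa(Q)$ is closed in $\Hh\times\overline{B_M}$. Hence
the function $m_M(Q)=\vol\bigl(K_M(Q)\setminus\Aa(Q)\bigr)$ is upper semicontinuous. The set $\Gg$ is the
intersection of the open set of fields vanishing only at $O$ with the open sets $\{m_M<1/j\}$, where $M$
and $j$ range over the positive integers. So it is a $G_\delta$.

Finally, the fields with a non-simple characteristic direction form an algebraic subset of~$\Hh$, being
the projection of a closed algebraic subset of $\Hh\times\PP^{n-1}(\C)$. This subset is proper, because it
does not contain $(z_1^{\nu+1},\dots,z_n^{\nu+1})$. Indeed, each characteristic direction of this field is
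spanned by a vector $v$ with $v_j^\nu\in\{0,1\}$ for all~$j$, and the eigenvalues of $L_v$ belong to
$\{\nu,-1\}$. Thus $Q+\ell R\in\Gg$ for almost every $(Q,\ell)\in\Hh\times\Pp$. By Fubini's theorem this
holds, for some fixed~$\ell$, for almost every~$Q$. Hence the complement of $\Gg$ is a null set.
\ep
\medbreak

The following proposition shows that completeness on an open set forces convergence to the origin at the
parabolic rate. It requires no genericity besides the isolated zero.

\begin{prop}\label{rate}
Assume that $O$ is the only zero of $Q\in\Hh$. Then every point of $F(Q)$ has a neighbourhood contained in
$K_M(Q)$ for some~$M$.
\end{prop}

\proc{Proof.}
There is $c>0$ such that $|Q(z)|\ge c|z|^{\nu+1}$ on~$\C^n$. Given a point of $F(Q)$, we can find a closed
ball $\overline U$ centred at this point and $\theta_0\in(0,\pi/2)$ such that $e^{i\theta/\nu}z$ is
complete for all $z\in\overline U$ and $|\theta|<\theta_0$. By \eqref{homog}, for $z\in\overline U$ the map
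$\phi_Q(\cdot,z)$ is defined on the sector $\{|\arg t|<\theta_0\}$. For each $t>0$ this sector contains the
disc of centre $t$ and radius $t\sin\theta_0$. Lemma~\ref{ko} gives
\[
t\,|\gamma_z(t)|^\nu\le\frac4{c\sin\theta_0}\qquad(t>0,\ z\in\overline U)\;.
\]
Since $\gamma_z(t)$ is also bounded for $(t,z)\in[0,1]\times\overline U$, the assertion follows from
\eqref{resc}.
\ep
\medbreak

\proc{Proof of Theorem~\ref{main}.}
In view of Proposition~\ref{generic}, it remains to prove (i)--(iii) for $Q\in\Gg$.

(i) The basins are open and consist of complete points, so $\Aa(Q)\subseteq F(Q)$. Conversely, by
Proposition~\ref{rate} each point of $F(Q)$ is the centre of a ball $U$ contained in some $K_M(Q)$. By the
definition of~$\Gg$, almost every point of $U$ lies in one of the finitely many basins. So some $\Aa(p)$
meets $U$ in a set of positive measure, and Lemma~\ref{vitali}, applied to $Y_Q$, gives
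$U\subseteq\Aa(p)$. Hence $F(Q)=\Aa(Q)$. The basins are open, connected and disjoint, and so they are the
components of $F(Q)$.

(ii) By Theorem~\ref{pb} and \eqref{homog}, for every $z$ and almost every $\theta$ the trajectory of $Q$
issuing from $e^{i\theta/\nu}z$ is either unbounded or tends to~$O$. Rotations preserve the measure, and so
by Fubini's theorem $\gamma_z$ is either unbounded or tends to $O$ for almost every~$z$. If $\gamma_z$
tends to $O$ and (b) fails, then $z\in K_M(Q)$ for some integer~$M$, by \eqref{resc}. Almost every such
point is in $\Aa(Q)$.

(iii) For each~$M$, the points of $J(Q)$ whose trajectory leaves $\overline{B_M}$ form a relatively open
subset of $J(Q)$. It is dense, because it contains the points that blow up. The assertion follows from
Baire's theorem.
\ep
\medbreak

\proc{Remark 5.1.}
Assume only that $Q$ has finitely many characteristic directions, simple or not. For almost every $\ell$,
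the field $Q+\ell R$ vanishes only at $O$ and $Y_\ell$ has finitely many zeros. Theorem~\ref{pbresc},
Proposition~\ref{rate} and Lemma~\ref{vitali} then show that, on each component of $F(Q+\ell R)$, the
curves $t^{1/\nu}\gamma_z(t)$ converge to one and the same nonzero vector. So every component is still
attracted along a non-degenerate characteristic direction.
\medbreak

\section{Germs tangent to the identity}\label{sec_germs}

Throughout this section $f$ is a germ tangent to the identity with leading term $Q\in\Hh$. We first
transfer the basins from $Q$ to~$f$. The next lemma is essentially Hakim's theorem
\cite{hakim97,arra}; we include a proof to get the uniformity we need.

\begin{lemma}\label{basin}
Let $p$ be an attracting vector of~$Q$, and let $K\subset\Aa(p)$ be compact. There is $\delta>0$ such that
$k^{1/\nu}f^k(\rho z)\to p$ for all $z\in K$ and $0<\rho<\delta$. For each such $\rho$ the convergence is
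uniform on~$K$.
\end{lemma}

\proc{Proof.}
Put $s_k=(\rho^{-\nu}+k)^{-1/\nu}$, $h_k=s_k^\nu$ and $w_k=f^k(\rho z)/s_k$, so that $w_0=z$. Since
$s_k/s_{k+1}=(1+h_k)^{1/\nu}$, as long as $w_k$ stays in a fixed bounded set and $\rho$ is small we have
\begin{equation}\label{euler}
w_{k+1}=w_k+h_k\bigl(Y_Q(w_k)+O(s_k)\bigr)\;.
\end{equation}
Here $s_k\le\rho$, $s_k\to0$ and $\sum_kh_k=\infty$.

Since $p$ is a sink, there are a Hermitian norm $\|\cdot\|$ and $\beta,\eta>0$ such that
\[
\|w+hY_Q(w)-p\|\le(1-\beta h)\|w-p\|
\]
whenever $\|w-p\|\le\eta$ and $h>0$ is small enough. There is a time at which the flow of $Y_Q$ maps $K$
into $\{\|w-p\|<\eta/2\}$. Now \eqref{euler} is Euler's method for $Y_Q$, with steps at most $\rho^\nu$ and
an error $O(\rho)$ in the field. So for small $\rho$ there is $k_0$ such that $\|w_{k_0}-p\|<\eta$ for all
$z\in K$. As long as $\|w_k-p\|\le\eta$ we have
\[
\|w_{k+1}-p\|\le(1-\beta h_k)\|w_k-p\|+Ch_ks_k\;,
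\]
with $C$ independent of $\rho$ and~$z$. If $C\rho\le\beta\eta$, this inequality keeps $w_k$ in the ball
$\{\|w-p\|\le\eta\}$ for all $k\ge k_0$. It then gives $w_k\to p$ uniformly, because $s_k\to0$ and
$\sum_kh_k=\infty$.
\ep
\medbreak

The blow-up points are harder to transfer. Comparing $f$ with $Q$ only shows that some orbits grow by a
large factor, whereas we want them to reach a fixed distance from the origin. We shall use complex time to
find a trajectory along which errors are amplified only polynomially.

\begin{lemma}\label{escape}
Assume that $O$ is the only zero of~$Q$. Let $z_0$ be a point that blows up, and let $\eps>0$. There are
$r,\delta>0$ such that, for $0<\rho<\delta$, the ball $B(\rho z_0,\rho\eps)$ contains a point whose
$f$-orbit leaves~$B_r$.
\end{lemma}

\proc{Proof.}
We begin by choosing the constants. Put $T=T_{z_0}$ and
\[
c=\tfrac12\min_{|z|=1}|Q(z)|\;,\qquad A=1+\max_{|z|=1}\bigl(|Q(z)|+\|DQ(z)\|\bigr)\;.
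\]
Choose $\eta>0$ with $2\eta A(|z_0|+\eps)^{\nu+1}<\eps$, and put
\[
\kappa=\frac\eta{T+1+\eta}\;,\qquad K=\frac8{c\kappa}+2^\nu\;,\qquad K_1=A\,(K^{1/\nu}+1)^\nu\;.
\]
Fix an integer $\sigma\ge K_1+1$.

Adding a homogeneous term of degree $d\ge\nu+2$ to a vector field with leading term $Q$ changes its time-1
map by that term, up to terms of degree greater than~$d$. So, by induction on the degree, there is a
polynomial field $X=Q+O(|z|^{\nu+2})$ such that
$f(z)-\phi_X(1,z)=O(|z|^{\nu(\sigma+1)+1})$. Choose $r\in(0,1)$ so small that on $\overline{B_{3r}}$ both
maps are defined and
\begin{gather}
c|z|^{\nu+1}\le|X(z)|\le A|z|^{\nu+1}\;,\qquad\|Df(z)-\id\|\le A|z|^\nu\;,\label{est1}\\
|f(z)-\phi_X(1,z)|\le\bigl(|z|^\nu/K\bigr)^{\sigma+1}\;.\label{est2}
\end{gather}

Put $L=\rho^{-\nu}$ and $y(t)=\phi_X(t,\rho z_0)$. We take $\rho$ so small that $\rho(|z_0|+\eps)<r$ and
$\eta L\ge1$. By \eqref{est1} and the choice of~$\eta$, for $|t|\le2\eta L$ the point $y(t)$ is defined and
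belongs to $B(\rho z_0,\rho\eps)$. For $0\le b\le(T+1)L$ consider the triangle
\[
\Delta_b=\{t\in\C:\Re t\ge-\eta L,\ |\Im t|\le\kappa(b-\Re t)\}\;.
\]
We have $|\Im t|\le\eta L$ on $\Delta_b$, and so
\begin{equation}\label{start}
y(t)\in B(\rho z_0,\rho\eps)\subset B_r\qquad\text{if $t\in\Delta_b$ and $\Re t\le\eta L$}\;.
\end{equation}
If $t\in\Delta_b$ and $\Re t\ge0$, the quantity $\mu_b(t)=\kappa(b-\Re t)-|\Im t|$ is at most $\eta L$, and
the distance from $t$ to $\de\Delta_b$ is at least $\mu_b(t)/2$. So, if $y$ is defined on $\Delta_b$ with
$|y|\le2r$, Lemma~\ref{ko} gives
\begin{equation}\label{wedge}
\mu_b(t)\,|y(t)|^\nu\le8/c\qquad(t\in\Delta_b,\ \Re t\ge0)\;.
\end{equation}

Call $b$ \emph{good} if $y$ is defined on $\Delta_b$ with $|y|<2r$. By \eqref{start}, all small $b$ are
good. We claim that $(T+1)L$ is not good when $\rho$ is small enough. Otherwise, along a sequence
$\rho\to0$, \eqref{wedge} would show that the curves $u_\rho(s)=\rho^{-1}y(Ls)$ satisfy
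$|u_\rho|^\nu\le8/(c\kappa)$ on $[0,T]$. They issue from $z_0$ and solve $u'=\rho^{-\nu-1}X(\rho u)$, and
these fields converge locally uniformly to~$Q$. A subsequence would then converge to a trajectory of $Q$
issuing from $z_0$ and defined on the closed interval $[0,T]$, against the definition of~$T$.

Let now $b$ be the supremum of the good values. Then $|y|<2r$ in the interior of $\Delta_b$, which
contains~$0$. Hence $y$ is defined on all of $\Delta_b$, with $|y|\le2r$. Being good is an open condition,
so $b$ is not good, and there is $t_*\in\Delta_b$ with $|y(t_*)|=2r$. By \eqref{start},
$\Re t_*>\eta L\ge1$. Let $m$ be the integer part of $\Re t_*$, and for $0\le k\le m$ put
\[
y_k=y(t_*-m+k)\;,\qquad d_k=m-k+r^{-\nu}\;.
\]
Then $y_{k+1}=\phi_X(1,y_k)$, and $y_0\in B(\rho z_0,\rho\eps)$ by \eqref{start}. Since
$\mu_b(t_*-m+k)\ge\kappa(m-k)$ and $|y_k|\le2r$, from \eqref{wedge} we get
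\begin{equation}\label{decay}
|y_k|^\nu\le K/d_k\;.
\end{equation}

Finally, we prove by induction that $x_k=f^k(y_0)$ is defined and satisfies
\[
|x_k-y_k|\le d_k^{-\sigma}\qquad(0\le k\le m)\;.
\]
This is clear for $k=0$; assume it for some $k<m$. Since $d_k^{-\sigma}\le d_k^{-1/\nu}\le r$, the segment
from $x_k$ to $y_k$ lies in $\overline{B_{3r}}$. By \eqref{est1} and \eqref{decay} we have
$\|Df\|\le1+K_1/d_k$ on this segment. Using \eqref{est2} and \eqref{decay} we obtain
\[
|x_{k+1}-y_{k+1}|\le\Bigl(1+\frac{K_1}{d_k}\Bigr)d_k^{-\sigma}+d_k^{-\sigma-1}
\le\Bigl(1+\frac\sigma{d_k}\Bigr)d_k^{-\sigma}\le(d_k-1)^{-\sigma}=d_{k+1}^{-\sigma}\;,
\]
as required. In particular $|x_m|\ge2r-r^{\nu\sigma}>r$, and the orbit of $y_0$ leaves~$B_r$.
\ep
\medbreak

\proc{Proof of Theorem~\ref{germs}.}
Put $\rho=|z|$, and recall that $J(Q)$ is invariant under positive dilations.

(i) By Theorem~\ref{main}.(i), the compact set of unit vectors at distance at least $\eps$ from $J(Q)$ is
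a finite union of compact subsets of the basins. We apply Lemma~\ref{basin} to each of them.

(ii) The points that blow up are dense in $J(Q)$. So we can cover the compact set
$J(Q)\cap\overline{B_{1+\eps}}$ by finitely many balls $B(z_j,\eps/2)$ whose centres blow up. We apply
Lemma~\ref{escape} to each $z_j$, with $\eps/2$ instead of~$\eps$, and we take the smallest of the
resulting values of $r$ and~$\delta$. If $\dist(z,J(Q))<\eps\rho$, then $|z/\rho-z_j|<3\eps/2$ for
some~$j$. Hence $B(\rho z_j,\rho\eps/2)\subseteq B(z,2\eps\rho)$, and we are done.
\ep
\medbreak

\proc{Proof of Corollary~\ref{converse}.}
(i) If $Q$ has an attracting direction, Lemma~\ref{basin} gives a parabolic domain for every germ with
leading term~$Q$. Conversely, the time-1 map of $Q$ has leading term~$Q$, and any parabolic domain of this
map is contained in $F(Q)$. By Theorem~\ref{main}.(i), $F(Q)$ is empty unless there is an attracting
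direction.

(ii) Fix $\eps\in(0,1/2)$, and take $r$ and $\delta$ from Theorem~\ref{germs}. There is $k_0$ such that
$f^k(\Omega)\subset B_r$ for $k\ge k_0$. By the continuity of the first $k_0$ iterates, there is
$\delta'\in(0,\delta)$ such that the orbit of each point of $\Omega\cap B_{2\delta'}$ stays in~$B_r$. Let
$z\in\Omega$, with $0<|z|<\delta'$. Since $z$ is not in a Hakim basin, case (ii) of Theorem~\ref{germs}
applies. The point it provides lies in $B_{2\delta'}$, and so it cannot belong to~$\Omega$. Hence
$\dist(z,\C^n\setminus\Omega)\le2\eps|z|$.
\ep
\medbreak

\section{Examples}\label{sec_ex}

The first example explains why our theorems are not statements about all the trajectories of all fields.

\proc{Example 7.1.}
Let $V$ be any polynomial vector field of degree at most $\nu+1$ on $\C^{n-1}$. In coordinates
$(x,y)\in\C\times\C^{n-1}$, put
\[
Q(x,y)=\Bigl(-\frac{x^{\nu+1}}\nu\,,\ x^{\nu+1}V(y/x)-\frac{x^\nu y}\nu\Bigr)\in\Hh\;.
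\]
The hyperplane $\{x=1\}$ is invariant for $Y_Q$, and the restriction of $Y_Q$ to it is~$V$. By
\eqref{resc}, every trajectory of $V$ is, up to a change of time, the projection to $\PP^{n-1}(\C)$ of a
trajectory of~$Q$. For instance, the Lorenz flow occurs in this way for a quadratic field on~$\C^4$.
\medbreak

The second shows that the conclusion of Theorem~\ref{main}.(i) can fail even when the zero is isolated and
all the characteristic directions are simple.

\proc{Example 7.2.}
Let $\beta_1,\dots,\beta_{n-1}\in\R$ be linearly independent over~$\Q$, and consider the quadratic field
\[
Q=-x^2\frac\de{\de x}+\sum_{j=1}^{n-1}\bigl((i\beta_j-1)\,xy_j+y_j^2\bigr)\frac\de{\de y_j}\;,
\]
which vanishes only at the origin. At a zero of $Y_Q$ we have $x\in\{0,1\}$, and $DY_Q$ is triangular. Its
eigenvalues are $1$ and $\pm1$ if $x=0$, and they are $-1$ and $\pm i\beta_j$ if $x=1$. So all the
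characteristic directions are simple, and none of them is attracting.

On the other hand, in terms of $v_j=y_j/(y_j+i\beta_jx)$ the trajectories are
\[
x(t)=\frac{x(0)}{1+x(0)t}\;,\qquad v_j(t)=v_j(0)\bigl(1+x(0)t\bigr)^{i\beta_j}\;.
\]
If $\Re x(0)>0$ and the $v_j(0)$ are small and nonzero, the trajectory is complete and tends to the origin.
The $\omega$-limit set of its projection to $\PP^{n-1}(\C)$ is a real torus of dimension $n-1$. Thus
$F(Q)\ne\emptyset$, although there are no basins.
\medbreak

Finally, both alternatives in Corollary~\ref{converse}.(i) occur on open sets of fields, for all $n\ge2$
and $\nu\ge1$.

\proc{Example 7.3.}
For the field $(z_1^{\nu+1},\dots,z_n^{\nu+1})$ all the directors of $[1:\dots:1]$ are equal to~$1$. So all
nearby fields have an attracting direction.

Jouanolou's field $(z_2^{\nu+1},\dots,z_n^{\nu+1},z_1^{\nu+1})$ is divergence-free and vanishes only at
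the origin. For $Q$ close to it, the zeros of $Y_Q$ lie in a fixed ball, on which the trace
$\dv Q+n/\nu$ of $DY_Q$ has positive real part. Hence $Y_Q$ has no sinks. By Theorem~\ref{main}, for
almost every $Q$ in this open set the points that blow up are dense in $\C^n$, and the set of non-escaping
points of the time-1 map has empty interior. By Corollary~\ref{converse}, every parabolic domain of every
germ with such a leading term is thin.
\medbreak

\end{document}
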